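\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Hodd}{\mathcal H^{\mathrm{odd}}(4)}
\newcommand{\Hhyp}{\mathcal H^{\mathrm{hyp}}(4)}
\newcommand{\Aff}{\mathrm{Aff}^+}
\newcommand{\eps}{\varepsilon}
\newcommand{\tp}{\tilde p}

\title{Primitive Teichm\"uller curves in genus three with a single zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every non-arithmetic Veech surface in $\Hodd$ is a Prym eigenform, and that every square-tiled surface in $\Hodd$ outside the Prym locus has Zariski dense Kontsevich--Zorich monodromy.
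The same method applies to the hyperelliptic component, and completes the classification of the primitive Teichm\"uller curves in $\mathcal H(4)$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Teichm\"uller curves}
A translation surface $(X,\omega)$ whose Veech group is a lattice is called a \emph{Veech surface}. Its $\mathrm{SL}_2(\R)$-orbit projects to a \emph{Teichm\"uller curve} in $\mathcal M_g$, which is \emph{primitive} if $(X,\omega)$ covers no translation surface of lower genus.
McMullen classified the primitive curves in genus two, and Le Fils \cite{LF24} classified the curves in genus three that cover them, their \emph{echoes}.
For the primitive curves in genus three there is only a conjectural list, see \cite[Problem 5.4]{McM23}.
We establish this list for forms with a single zero.

The stratum $\mathcal H(4)$ has two components, $\Hodd$ and $\Hhyp$ \cite{KZ03}.
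The first contains the \emph{Prym locus}: the forms with an involution $\iota$ such that $\iota^*\omega=-\omega$ and $X/\iota$ is a torus.
McMullen \cite{McM06} found in this locus an infinite family of Teichm\"uller curves $W_D(4)$, which are primitive when $D$ is not a square.
Our main result is that $\Hodd$ contains no other primitive curve.

\begin{theorem}\label{thOdd}
Every primitive Teichm\"uller curve generated by a form in $\Hodd$ is a component of a Prym curve $W_D(4)$, with $D$ not a square.
\end{theorem}

A variant of the argument handles $\Hhyp$, where the known primitive curves are two examples of Veech \cite{V89}. We thus obtain the whole stratum.

\begin{theorem}\label{thAll}
The primitive Teichm\"uller curves generated by forms in $\mathcal H(4)$ are the components of the curves $W_D(4)$ with $D$ not a square, the curve of the double regular heptagon, and the curve of the regular dodecagon.
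\end{theorem}

The components in question are known \cite{LN14}. For $D$ not a square, $W_D(4)$ is non-empty exactly when $D\equiv 0,1,4 \bmod 8$, and it has one component if $D$ is even and two if $D$ is odd.
The strata of genus three with several zeroes are not treated here.

\subsection{The flat viewpoint}
Nguyen--Wright \cite{NW14} and Aulicino--Nguyen--Wright \cite{ANW16} proved that a $\mathrm{GL}_2^+(\R)$-orbit in $\mathcal H(4)$ is closed, dense in a component, or dense in the Prym locus.
Closed orbits are those of Veech surfaces, so Theorem \ref{thAll} gives the following.

\begin{cor}
Suppose that the $\mathrm{GL}_2^+(\R)$-orbit of $(X,\omega)\in\mathcal H(4)$ contains neither a square-tiled surface, nor the double regular heptagon, nor the regular dodecagon.
If $(X,\omega)$ is not in the Prym locus, then this orbit is dense in its component of $\mathcal H(4)$.
\end{cor}

\subsection{Monodromy representation}
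The affine group $\Aff(X,\omega)$ preserves the tautological plane $V_1=\langle \operatorname{Re}\omega,\operatorname{Im}\omega\rangle\subset H^1(X,\R)$.
Its image in $\mathrm{Sp}(V_1^\perp)\simeq\mathrm{Sp}_4(\R)$ is the \emph{Kontsevich--Zorich monodromy}.
Our proof does not distinguish between arithmetic and non-arithmetic surfaces, and yields a stronger form of Theorem \ref{thOdd}.

\begin{theorem}\label{thMono}
Every Veech surface in $\Hodd$ outside the Prym locus lies in the $\mathrm{GL}_2^+(\R)$-orbit of a square-tiled surface, and its Kontsevich--Zorich monodromy is Zariski dense in $\mathrm{Sp}_4(\R)$.
\end{theorem}

\subsection{Earlier work}
Combining \cite{NW14,ANW16} with a theorem of Matheus and Wright \cite{MW15} shows that $\mathcal H(4)$ contains finitely many primitive curves outside the Prym locus.
Similarly, Theorem \ref{thMono} holds up to finitely many exceptions by Eskin--Filip--Wright \cite{EFW18}.
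These arguments are not effective.
Bainbridge, Habegger and M\"oller \cite{BHM16} gave an effective proof of finiteness for cubic trace fields, with bounds too large for a classification.
Winsor \cite{W} and Lee \cite{L26a,L26b} classified the curves whose trace field has degree $g$ in $\mathcal H^{\mathrm{hyp}}(g-1,g-1)$, and in $\mathcal H^{\mathrm{hyp}}(2g-2)$ for $g\geqslant5$.
Their methods rely on this assumption on the degree, which fails for the Prym curves and for the dodecagon.

We start from an idea of \cite{BHM16}, based on \cite{CM12,YZ13} and also used by Lee: the Harder--Narasimhan filtration of the Hodge bundle forces a second eigenform to vanish at the zero of $\omega$.
These works exploit this on the stable curve at a cusp.
We also expand it to first order along the Teichm\"uller curve, with the classical variational formulas for plumbing \cite{Y80}.
This constrains the moduli and the twists of the cylinders in every direction.
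We then change direction, in the spirit of the butterfly moves used in \cite{LN14}, and find that the constraints are incompatible outside the Prym locus.
No computer calculation is needed.

\subsection{Organisation of the article}
In Section \ref{secSplit} we reduce our theorems to the classification of the Veech surfaces whose cohomology splits into three planes.
Section \ref{secCusp} contains the expansion at a cusp.
We describe the cusps in $\Hodd$ in Section \ref{secOddCusp}, and prove Theorems \ref{thOdd} and \ref{thMono} in Section \ref{secOdd}.
Section \ref{secHyp} treats $\Hhyp$ and finishes the proof of Theorem \ref{thAll}.

\section{Split Veech surfaces}\label{secSplit}

Throughout, $(X,\omega)$ is a Veech surface in $\mathcal H(4)$ with zero $P$. We freely replace it by another surface of its $\mathrm{GL}_2^+(\R)$-orbit.
A cover from genus three to genus two is unramified, so $(X,\omega)$ covers no surface of genus two.
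By \cite{GJ00}, the following are therefore equivalent: the surface is primitive; its orbit contains no square-tiled surface; its trace field is not $\Q$.

\subsection{Cylinders}
By \cite{V89}, the direction of any saddle connection decomposes $X$ into cylinders with commensurable moduli.
Suppose that the horizontal direction has cylinders $C_1,\dots,C_r$, with circumferences $c_i$, heights $h_i$ and core curves $\gamma_i$.
We write their moduli as $h_i/c_i=\mu m_i$, where the $m_i$ are positive integers with greatest common divisor one.
The horizontal saddle connections form a graph with one vertex and five edges, the \emph{spine}.
As it is connected, the $\gamma_i$ are independent in homology and $r\leqslant3$.

The affine group contains the multitwist $T$ that twists $m_i$ times in $C_i$. Up to Poincar\'e duality and a sign,
\begin{equation}\label{twist}
(T-1)a=\sum_i m_i\,a(\gamma_i)\,\gamma_i\qquad\text{for } a\in H^1(X,\R).
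\end{equation}
Thus $T-1$ has rank $r$ and square zero.

A cylinder is \emph{simple} if each of its two boundary components is a single saddle connection.
A horizontal saddle connection $e$ is \emph{self-adjacent} if the same cylinder $C$ lies on both of its sides.
A parallelogram in $C$ joining the two copies of $e$ then closes up to a transverse simple cylinder. We denote by $D(e)$ any such cylinder.
If $r\leqslant 2$, there is a self-adjacent saddle connection, since otherwise the spine would be disconnected.
As $D(e)$ does not fill $X$, some direction has at least two cylinders.

\subsection{Splittings}
\begin{defn}
The surface is \emph{split} if $H^1(X,\R)=V_1\oplus V_2\oplus V_3$, where the $V_j$ are symplectically orthogonal planes, invariant under a finite index subgroup of $\Aff(X,\omega)$, and compatible with the Hodge decomposition at every point of the Teichm\"uller disc.
\end{defn}

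The trace field is totally real, and M\"oller \cite[Proposition 2.4]{M06} proved that the Galois conjugates of $V_1$ are orthogonal subvariations of Hodge structure.
If the field is cubic they give the splitting. If it is quadratic, we add their orthogonal complement.
Hence \emph{a primitive Veech surface in $\mathcal H(4)$ is split}.
Our main task is to prove the following.

\begin{theorem}\label{thSplit}
A split Veech surface in $\Hodd$ lies in the Prym locus.
\end{theorem}

\subsection{The Hodge bundle}
Pass to a finite cover of the Teichm\"uller curve that carries a family of stable curves over its compactification.
The Hodge bundle is $L_1\oplus F$, where $L_1$ is spanned by $\omega$ and $F$ comes from $V_1^\perp$.
Let $N$ be the cotangent line bundle at $P$, and $n=\deg N$.
Since $\omega$ vanishes to order four at $P$ on every fibre, $L_1\simeq N^5$, and so $n>0$.

Set $k=1$ in $\Hodd$ and $k=2$ in $\Hhyp$.
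Chen and M\"oller \cite{CM12} proved that the degree of the Hodge bundle is $\frac85\deg L_1$ in the first case and $\frac95\deg L_1$ in the second. Thus $\deg F=(k+2)n$.
The next lemma adapts an argument of \cite{BHM16}.

\begin{lemma}\label{lemHN}
There is an exact sequence $0\to L\to F\to N\to 0$, where $L\simeq N^{k+1}$.
On every fibre, smooth or not, the non-zero forms in $L$ vanish to order exactly $k$ at $P$.
If $F$ is a direct sum of two line bundles, then one of them is $L$.
\end{lemma}
\begin{proof}
All the fibres are irreducible, so their canonical systems have no base point at $P$.
Evaluation at $P$ thus maps $F$ onto $N$, and its kernel $L$ has degree $(k+1)n$.
On a smooth fibre the forms vanish at $P$ to the orders $0,k,4$.
The $k$-th derivative therefore defines a non-zero map $L\to N^{k+1}$, which is an isomorphism since the degrees agree.
If $L$ projected non-trivially to both summands of $F$, we would have $\deg F\geqslant 2\deg L$, which is false.
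\end{proof}

For a split surface, $F=L_2\oplus L_3$, where $L_j$ is the Hodge line of $V_j$. We choose the labels so that $L_2=L$.

\begin{lemma}\label{lemDense}
If the Kontsevich--Zorich monodromy is not Zariski dense, then the surface is split.
\end{lemma}
\begin{proof}
The connected irreducible algebraic subgroups of $\mathrm{Sp}_4(\C)$ are $\mathrm{Sp}_4$ and the image of $\mathrm{SL}_2$ in its third symmetric power.
The latter contains no element $T\neq1$ with $(T-1)^2=0$, whereas a direction with at least two cylinders provides one.
So $V_1^\perp\otimes\C$ is reducible over a finite cover. By Deligne's semisimplicity theorem \cite{D87}, it is a non-trivial direct sum of complex variations of Hodge structure.

A summand with only one Hodge type is unitary, and it or its conjugate would give a quotient of $F$ of degree zero. This is impossible by Lemma \ref{lemHN}.
Hence there are two summands, both irreducible of rank two, and one of them, $W$, has Hodge line $L$.
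The Hodge line of $\overline W$ is dual to $W^{0,1}$, so it has the same degree as $L$ and equals $L$.
Thus $W=\overline W$. We take for $V_2$ the real points of $W$, and for $V_3$ its orthogonal complement in $V_1^\perp$.
\end{proof}

\section{Expansion at a cusp}\label{secCusp}

From now on the surface is split. In this section the horizontal direction has $r\geqslant2$ cylinders.

\subsection{Plumbing}
Cut each $C_i$ along its core and extend both halves to infinity.
We obtain a closed Riemann surface $Y$ of genus $3-r$, on which $\omega$ has the single zero $P$ and simple poles $p_i,\tp_i$, with residues $\pm\rho_i$, where $\rho_i=c_i/(2\pi\sqrt{-1})$.
Let $Y^\circ$ be $Y$ minus the poles.
Exponentiating the flat coordinate gives coordinates $\alpha_i$ at $p_i$ and $\beta_i$ at $\tp_i$, in which
\[\omega=\rho_i\,d\alpha_i/\alpha_i=-\rho_i\,d\beta_i/\beta_i.\]
Let $X_t$ be the surface obtained by the gluings $\alpha_i\beta_i=t_i$. The form $\omega$ descends to every $X_t$, and $X_0$ is the stable curve at the cusp.
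The modulus of $t_i$ records the height of $C_i$, and its argument records the twist.
The image of $X$ under $\left(\begin{smallmatrix}1&\operatorname{Re}\tau\\0&\operatorname{Im}\tau\end{smallmatrix}\right)$ is $X_t$, with
\[t_i=u_i\,q^{m_i},\qquad q=e^{2\pi\sqrt{-1}\,\mu\tau},\]
for some non-zero constants $u_i$. A horizontal shear rotates $q$. We put
\[m=\min_i m_i,\qquad I=\{i\mid m_i=m\}.\]

The multitwist $T$ preserves each $V_j$, because a power of it does and $(T-1)^2=0$.
The rank of $T-1$ on each plane is at most one. So if $r=3$, then $T$ acts non-trivially on all three planes.
If $r=2$, then $T$ still acts non-trivially on $V_2$.
Otherwise the classes in $V_2$ would vanish on the $\gamma_i$ by \eqref{twist}, and the fibre of $L_2$ at the cusp would be spanned by a holomorphic form on the torus $Y$. Such a form does not vanish at $P$.

Let $j=2$, or $j=3$ if $r=3$. Choose $a_j\in V_j$ with $b_j=(T-1)a_j\neq0$.
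Along the Teichm\"uller disc, $L_j$ is spanned by a form $\omega_j$ whose class is
\begin{equation}\label{class}
[\omega_j]=a_j+\varphi_j(\tau)\,b_j
\end{equation}
for some function $\varphi_j$.
By \eqref{twist}, the periods of $\omega_j$ along the cycles of $Y^\circ$ are constant.

We extend $\omega_j$ to all small $t$ by prescribing its periods along the $\gamma_i$ and, if $r=2$, along one non-separating curve of $Y$.
Then $\omega_j(t)$ is holomorphic in $t$, including at $t=0$.
Put $x=\omega_2(0)/\omega$.
By Lemma \ref{lemHN}, the function $x$ on $Y$ has a single pole, at $P$, of order $4-k$.
Moreover $x(p_i)=x(\tp_i)=a_2(\gamma_i)/c_i$ is real.

\subsection{The first variation}
\begin{lemma}\label{lemVar}
The derivative $\partial\omega_2/\partial t_i(0)$ is a meromorphic form on $Y$ with no poles outside $p_i$ and $\tp_i$. Its principal parts there are the differentials of
\[-\rho_i\,\frac{dx}{d\beta_i}(\tp_i)\,\frac1{\alpha_i}\qquad\text{and}\qquad \rho_i\,\frac{dx}{d\alpha_i}(p_i)\,\frac1{\beta_i}.\]
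The form $\sum_{i\in I}u_i\,\partial\omega_2/\partial t_i(0)$ is the differential of a meromorphic function $G$ with $G(P)=0$, and $G$ vanishes at $P$ to order at least $k+1$.
\end{lemma}
\begin{proof}
On the annulus $\alpha_i\beta_i=t_i$ we have
\begin{equation}\label{laurent}
\frac{\omega_2(t)}{\omega}=x(p_i)+\sum_{l\geqslant1}\bigl(A_l(t)\alpha_i^l+B_l(t)\beta_i^l\bigr),
\end{equation}
where $A_l$ and $B_l$ are holomorphic in $t$.
Substitute $\beta_i=t_i/\alpha_i$. To first order in $t$, the only negative power of $\alpha_i$ is $t_iB_1(0)/\alpha_i$.
This gives the principal part at $p_i$, and the one at $\tp_i$ is obtained in the same way.
The form in the last statement is the coefficient of $q^m$ in the expansion of $\omega_2$ along the Teichm\"uller disc.
There, the periods of $\omega_2$ on $Y^\circ$ are constant and $\omega_2$ vanishes to order $k$ at $P$.
\end{proof}

\begin{lemma}\label{lemTwo}
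In $\Hodd$, the cylinders of a direction with two cylinders have the same modulus. In $\Hhyp$, no direction has exactly two cylinders.
\end{lemma}
\begin{proof}
Let $r=2$, so that $Y$ is an elliptic curve with origin $P$.

In $\Hodd$, suppose that $I=\{1\}$.
The function $x$ has degree three and $x(p_1)=x(\tp_1)$, so $dx$ does not vanish at both points.
Thus $G$ is non-constant, has at most two poles, and has a double zero at $P$.
Its divisor is $2P-p_1-\tp_1$, whence $\tp_1=-p_1$.
Write $x=A\wp'+B\wp+C$ with $A\neq0$. From $x(p_1)=x(-p_1)$ we get $\wp'(p_1)=0$, that is $p_1=\tp_1$, a contradiction.

In $\Hhyp$, the function $x$ has degree two, so $dx$ does not vanish at the $p_i$ and $G$ is non-constant.
It is odd under the hyperelliptic involution, so it vanishes at the four fixed points of this involution on $Y$, and to order three at $P$.
It has thus at least six zeroes, but at most four poles.
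\end{proof}

\subsection{Directions with three cylinders}
Let now $r=3$, and choose a coordinate $z$ on $Y=\mathbb P^1$ with $P=\infty$.
Then $x$ and $y=\omega_3(0)/\omega$ are polynomials of degrees $4-k$ and $4$.
Since $a_3$ is symplectically orthogonal to $(T-1)V_1$ and to $(T-1)V_2$, formula \eqref{twist} gives
\begin{equation}\label{orth}
\sum_i m_i\rho_i^2\,y(p_i)=\sum_i m_i\rho_i^2\,x(p_i)\,y(p_i)=0.
\end{equation}
We replace the $t_i$ by the parameters $\eps_i=t_i/(\alpha_i'(p_i)\beta_i'(\tp_i))$.
To first order, the gluing then identifies $z$ with $\tilde z$ when $(z-p_i)(\tilde z-\tp_i)=\eps_i$.
Let $f(\eps)$ be the value of $\omega_2$ at $P$ in the coordinate $1/z$. It vanishes along the Teichm\"uller disc.

\begin{prop}\label{propEq}
The linear part of $f$ is $\sum_{i=1}^3\rho_i\eps_i\,(x'(p_i)-x'(\tp_i))$. Along the Teichm\"uller disc,
\begin{align}
\sum_{i\in I}\rho_i\,\eps_i\,\bigl(x'(p_i)-x'(\tp_i)\bigr)&=0,\label{eqA}\\
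\sum_{i\in I}\rho_i^2\,\eps_i\,\bigl(x'(p_i)y'(\tp_i)+x'(\tp_i)y'(p_i)\bigr)&=0.\label{eqB}
\end{align}
\end{prop}
\begin{proof}
By Lemma \ref{lemVar}, the linear part of $\omega_2$ is the differential of
\[\sum_i\rho_i\eps_i\left(\frac{x'(p_i)}{z-\tp_i}-\frac{x'(\tp_i)}{z-p_i}\right).\]
This gives the linear part of $f$, and \eqref{eqA}.

Let $v_i=\rho_ix(p_i)$ and $v_i'=\rho_iy(p_i)$.
By \eqref{laurent}, the primitive of $\omega_2$ that vanishes at $P$ has expansions
\[v_i\log\alpha_i+\kappa_i(q)+\cdots\qquad\text{and}\qquad -v_i\log\beta_i+\tilde\kappa_i(q)+\cdots\]
on the two sides of the $i$-th annulus. The dots stand for one and the same Laurent series without constant term.
The period of $\omega_2$ along a cycle crossing only $C_i$, once, is therefore $v_i\log t_i+\kappa_i-\tilde\kappa_i$.
By \eqref{twist} and \eqref{class}, the variation of these three periods is proportional to $(m_iv_i)_i$, as is that of their logarithmic terms.
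Since $\sum m_iv_iv_i'=0$ by \eqref{orth}, the sum $\sum v_i'(\kappa_i-\tilde\kappa_i)$ is constant.

The coefficients of $q^m$ in $\kappa_i$ and $\tilde\kappa_i$ are the constant terms $g_i$ and $\tilde g_i$ of $G$ in the coordinates $\alpha_i$ and $\beta_i$.
Hence $\sum v_i'(g_i-\tilde g_i)=0$.
The sum of the residues of $G\,\omega_3(0)$ is zero, and it equals
\[\sum_i v_i'(g_i-\tilde g_i)-\sum_{i\in I}u_i\rho_i^2\left(\frac{dx}{d\beta_i}(\tp_i)\frac{dy}{d\alpha_i}(p_i)+\frac{dx}{d\alpha_i}(p_i)\frac{dy}{d\beta_i}(\tp_i)\right).\]
This proves \eqref{eqB}.
\end{proof}

These equations are unchanged if we multiply $x$ or $y$ by a constant, add constants to them, or exchange $p_i$ and $\tp_i$ while changing the sign of $\rho_i$.
As $\omega$ vanishes at $P$ on every $X_t$, an affine change of $x$ only multiplies $f$ by a constant.

\subsection{Real cusps}\label{secReal}
We say that the cusp is \emph{real} if, after affine changes of $z$ and $x$, the polynomial $x$ is real and either all the poles are real, or $\tp_i=\bar p_i$ for all $i$.
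Complex conjugation is then an isometry of $(Y^\circ,|\omega|)$. It induces an antiholomorphic isomorphism from the surface with parameters $\eps$ to the one with parameters $\bar\eps$.
Hence $f$ has real Taylor coefficients, up to a constant factor.

\begin{lemma}\label{lemReal}
Suppose that the cusp is real and that the three coefficients of the linear part of $f$ are non-zero.
If $|I|=3$, suppose also that \eqref{eqA} and \eqref{eqB} are independent and proportional to real equations.
Then $|I|\geqslant2$, $m=1$, and after a horizontal shear all the constants $\eps_i/q^{m_i}$ are real.
\end{lemma}
\begin{proof}
Equation \eqref{eqA} forces $|I|\geqslant2$.
The vector $(\eps_i)_{i\in I}$ lies on a line defined by real equations, so after rotating $q$ it is $q^m$ times a real vector.
If $l\notin I$, the implicit function theorem applied to $f=0$ expresses $\eps_l$ as a real power series in the other two parameters, hence in $q^m$.
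So $\eps_l/q^{m_l}$ is real and $m$ divides $m_l$. As the $m_i$ have no common factor, $m=1$.
\end{proof}

Let us list the cylinder diagrams of the real cusps.

Suppose first that the poles are real, and number them $1,\dots,6$ from left to right.
The real axis is made of vertical lines. The interval between the poles $j$ and $j+1$ crosses the spine once, at the midpoint of a saddle connection $e_j$.
So the $j$-th half-cylinder is bounded by $e_{j-1}$ and $e_j$, with the convention that $e_0$ and $e_6$ are empty.
Paired poles have opposite parities and equal circumferences, which leaves three pairings.
\begin{itemize}
\item The \emph{staircase} $(16)(25)(34)$. Rotating each cylinder by $\pi$ defines an involution with eight fixed points, so the surface lies in $\Hhyp$.
\item \emph{Type $A^+$}, $(16)(23)(45)$. The saddle connections $e_1,e_3,e_5$ have the same length, and we call them the \emph{slits}. The three cylinders are glued cyclically along the slits. One of them is simple, and the other two have the self-adjacent saddle connections $e_2$ and $e_4$.
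\item \emph{Type $B$}, $(14)(25)(36)$. No cylinder is simple.
\end{itemize}

Suppose now that $\tp_i=\bar p_i$.
The real axis is a horizontal saddle connection $e_0$, and each half-plane contains two other saddle connections. If these are nested, we get the staircase again. Otherwise we get the following diagram.
\begin{itemize}
\item \emph{Type $A^-$}. A central cylinder has boundaries $e_0,e,\hat e$ and $e_0,e',\hat e'$, in the same cyclic order. One simple cylinder joins $e'$ to $e$, and another joins $\hat e'$ to $\hat e$.
\end{itemize}
In type $A^-$, we have $\eps_i>0$ exactly when the vertical segments in $C_i$ join each boundary point to its complex conjugate. In general $\arg(\eps_i)/2\pi$ measures the twist from this position, as a fraction of $c_i$.
The names $A^\pm$ and $B$ are those of the Prym diagrams in \cite{LN14}, but we do not assume any symmetry of the lengths.

\section{Cusps in the odd component}\label{secOddCusp}

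In this section $(X,\omega)\in\Hodd$ is split and has three horizontal cylinders.

\subsection{Coordinates}
After affine changes, $x=z^3-3az$.
Let $s_i$ be the third root of $x-x(p_i)$. Then $p_i$ and $\tp_i$ are the roots of
\[Q_i(z)=z^2+s_iz+s_i^2-3a,\]
and $d_i=p_i-\tp_i$ satisfies $d_i^2=12a-3s_i^2$. In particular the $s_i$ are distinct.

Up to an affine change, $y=y_0-s_*x$, where $y_0=z^4+bz^2+b'z$ and $s_*$ is a constant.
The condition $y_0(p_i)=y_0(\tp_i)$ reads $s_i^3-(6a+b)s_i+b'=0$.
Therefore $s_1+s_2+s_3=0$. Writing
\[S(s)=\prod_i(s-s_i)=s^3+\sigma_2s-\sigma_3,\qquad \nu=3a+\sigma_2,\]
we have $b=-6a-\sigma_2$ and $b'=-\sigma_3$. Reducing modulo $Q_i$, we find
\begin{equation}\label{values}
\begin{aligned}
x(p_i)&=\sigma_3-\nu s_i, & y_0(p_i)&=\nu(s_i^2-3a),\\
x'(p_i)&=\tfrac12d_i(d_i-3s_i), & y_0'(p_i)&=-d_i(\sigma_2+s_id_i).
\end{aligned}
\end{equation}
The values at $\tp_i$ are obtained by changing the sign of $d_i$.
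For $\{i,j,l\}=\{1,2,3\}$ we also have
\begin{equation}\label{qvalues}
Q_j(p_i)=(s_j-s_i)(p_i-s_l),\qquad (p_i-s_j)(p_i-s_l)=\nu,\qquad Q_i(s_l)=-\nu.
\end{equation}
As the poles are distinct, $\nu\neq0$.
Since $\omega$ is a multiple of $dz/(Q_1Q_2Q_3)$, the $\rho_i$ are proportional to $1/(d_iS'(s_i))$.

With $K_i=\eps_i/S'(s_i)$, the linear part of $f$ is a non-zero multiple of $\sum_{i=1}^3K_is_i$. Equations \eqref{eqA} and \eqref{eqB} become
\begin{equation}\label{oddEq}
\sum_{i\in I}K_is_i=0,\qquad\sum_{i\in I}K_i\frac{\psi(s_i)}{S'(s_i)}=0,
\end{equation}
where $\psi(s)=s(4a+\sigma_2-s^2)+2s_*(a-s^2)$.

It remains to find $s_*$. By \eqref{orth}, the numbers $m_i\rho_i^2y(p_i)$ are proportional to $1/S'(s_i)$, so the $y(p_i)$ are proportional to $d_i^2S'(s_i)/m_i$.
By \eqref{values}, they depend affinely on $s_i^2+s_*s_i$.
The sums $\sum_i s_i^l/S'(s_i)$ are equal to $0,0,1,0$ for $l=0,1,2,3$, and we deduce
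\begin{equation}\label{mean}
s_*=\frac{\sum_i s_i\,d_i^2/m_i}{\sum_i d_i^2/m_i}.
\end{equation}

\begin{lemma}
The cusp is real.
\end{lemma}
\begin{proof}
The values $x(p_i)$ were real before the affine change of $x$, so they are collinear. By \eqref{values}, so are the $s_i$.
Their sum is zero, so after a rotation of $z$ they are real.
The $c_i$ are real, hence the numbers $d_i^2=12a-3s_i^2$ have the same argument.
Two of them have a non-zero real difference.
So they are all real and of the same sign, and $a$ is real.
\end{proof}

\begin{lemma}\label{lemPrym}
If one of the $s_i$ is zero, then $(X,\omega)$ lies in the Prym locus.
\end{lemma}
\begin{proof}
Say $s_2=0$, so that $s_1=-s_3$.
The involution $z\mapsto-z$ sends $\omega$ to $-\omega$ and preserves $x\omega$.
It identifies the surfaces with parameters $(\eps_1,\eps_2,\eps_3)$ and $(\eps_3,\eps_2,\eps_1)$, and reverses the coordinate at $P$.
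So $f$ changes sign when $\eps_1$ and $\eps_3$ are exchanged, and $f=(\eps_1-\eps_3)g$ with $g$ holomorphic.
The linear part of $f$ is not zero, so $g(0)\neq0$.
Hence $\eps_1=\eps_3$ along the Teichm\"uller disc, and the involution descends to $X$.
It fixes $P$ and $X$ is not hyperelliptic, so the quotient is a torus.
\end{proof}

\subsection{Outside the Prym locus}
Suppose that $(X,\omega)$ is not in the Prym locus.
Replacing $z$ by $-z$ and relabelling if necessary, we may assume that
\[s_1<0<s_2<s_3.\]

\begin{prop}\label{propOdd}
The direction has type $A^+$, $A^-$ or $B$, and the following hold.
\begin{enumerate}
\item The three circumferences are distinct. In type $A^+$, the longest cylinder is $C_1$. In type $A^-$, we have $c_1<c_3<c_2$, so $C_2$ is the central cylinder.
\item We have $|I|\geqslant2$ and $m=1$. After a horizontal shear, all the constants $\eps_i/q^{m_i}$ are real.
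\item There are constants $\lambda_1,\lambda_2>0$ such that $\eps_3=\lambda_1\eps_1+\lambda_2\eps_2$, where the terms with index outside $I$ are replaced by zero.
\item The cylinder $C_1$ has minimal modulus.
\end{enumerate}
\end{prop}
\begin{proof}
The list of types comes from Section \ref{secReal}.

(1) Put $\delta_i=|s_j-s_l|$, so that $\delta_1<\delta_3<\delta_2$.
We have $d_i^2=\delta_i^2+4\nu$, and the $c_i$ are proportional to $\delta_i/|d_i|$.
So the $c_i^{-2}$ are proportional to $|1+4\nu/\delta_i^2|$, and the three numbers $1+4\nu/\delta_i^2$ have the same sign.
They are negative in type $A^-$, which gives $c_1<c_3<c_2$. They are positive when the poles are real.
In that case $Q_j(p_i)Q_j(\tp_i)=-(s_j-s_i)^2\nu$ by \eqref{qvalues}, so the pairs of poles interlace exactly when $\nu>0$.
Thus $\nu<0$ in type $A^+$, which gives $c_1>c_3>c_2$, and $\nu>0$ in type $B$, which gives $c_1<c_3<c_2$.

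(2) We apply Lemma \ref{lemReal}, and only need to check that the equations \eqref{oddEq} are independent when $|I|=3$.
If they were not, then for some $\lambda$ the polynomial $\psi(s)-\lambda sS'(s)$ would be a multiple of $S$.
Comparing the terms in $s^2$ gives $s_*=0$.
But when the $m_i$ are equal, \eqref{mean} is a non-zero multiple of $\sum s_i^3=3\sigma_3\neq0$.

(3) This is the first equation in \eqref{oddEq}, as the numbers $s_i/S'(s_i)$ have signs $-,-,+$.

(4) Suppose on the contrary that $I=\{2,3\}$.
Rescale $z$ so that $s_1=-1$, and put $u=s_2s_3\in(0,\frac14)$. Then $s_2+s_3=1$ and $\sigma_2=u-1$.
Eliminating $K_2$ and $K_3$ from \eqref{oddEq} gives
\[s_3(s_3+1)\psi(s_2)+s_2(s_2+1)\psi(s_3)=0.\]
Using $s_i^2=s_i-u$ for $i=2,3$, this becomes
\[s_*Z=2u\nu,\qquad\text{where } Z=2a(u-1)+u(1+2u).\]
Let $W=\sum(4a-s_i^2)=12a+2u-2$.
For equal $m_i$, the weighted mean \eqref{mean} would be $3u/W$.
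Since $m_1>m_2=m_3$, the smallest of the $s_i$ receives less weight, and so $s_*>3u/W$.

If the poles are real, then $a>\frac14$, $W>0$ and $Z<\frac12(4u-1)(u+1)<0$.
Otherwise $4a<s_2^2<u$, so $W<0$ and $Z>0$.
In both cases $ZW<0$, and the inequality $2u\nu/Z>3u/W$ says that
\[\Phi(a):=2\nu W-3Z=72a^2+30(u-1)a+4-11u-2u^2\]
is negative.
But $\Phi$ reaches its minimum at $\frac5{24}(1-u)$, which lies between $\frac u4$ and $\frac14$, and
\[\Phi(\tfrac u4)=(1-4u)(4-\tfrac52u)>0,\qquad \Phi(\tfrac14)=(1-4u)(1+\tfrac12u)>0.\]
So $\Phi(a)>0$ both for $a<\frac u4$ and for $a>\frac14$, a contradiction.
\end{proof}

\section{Classification in the odd component}\label{secOdd}

We now prove Theorem \ref{thSplit}. Suppose that $(X,\omega)\in\Hodd$ is split and is not in the Prym locus.
Lemma \ref{lemTwo} and Proposition \ref{propOdd} then apply in every direction with two or three cylinders.

\subsection{Finding a direction of type $A^-$}
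\begin{lemma}\label{lemSelf}
Suppose that there are at least two horizontal cylinders, and let $e$ be a self-adjacent horizontal saddle connection.
\begin{enumerate}
\item If the direction of $D(e)$ has two cylinders, then $e$ is strictly shorter than every other horizontal saddle connection.
\item If the horizontal direction has type $A^+$, then the direction of $D(e)$ does not.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Shear so that $D(e)$ is vertical. Its modulus is $|e|/h$, where $h$ is the height of the horizontal cylinder containing it.
The other vertical cylinder crosses every horizontal cylinder, so its circumference is larger than $h$.
Its height is at most the length of any other horizontal saddle connection $e'$, since $e'$ crosses it.
The two moduli are equal by Lemma \ref{lemTwo}, so $|e|<|e'|$.

(2) Consider the two angles at $P$ that separate the boundary components of a simple cylinder, measured outside it.
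For the simple cylinder of a direction of type $A^+$, both angles are $4\pi$.
For $D(e)$, one of them is $2\pi$.
Indeed, the complement of $D(e)$ in its horizontal cylinder is a parallelogram, glued along a slit to the horizontal simple cylinder.
The two corners of the parallelogram on this slit and the corner of that simple cylinder add up to $2\pi$.
\end{proof}

\begin{lemma}\label{lemMinus}
Some direction has type $A^-$.
\end{lemma}
\begin{proof}
Suppose first that $X$ has no simple cylinder.
Then no saddle connection is self-adjacent, so every periodic direction has three cylinders and type $B$.
By Proposition \ref{propOdd}(2), after a shear the $\eps_i$ of the horizontal direction are real.
Complex conjugation then descends to a reflection of $X$, whose fixed set is vertical and contains $P$.
This reflection fixes a vertical saddle connection pointwise, and exchanges the cylinders on its two sides.
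The vertical circumferences are distinct, so these cylinders coincide. The saddle connection is self-adjacent, a contradiction.

So $X$ has a simple cylinder.
If its direction has two cylinders, then the other cylinder has three self-adjacent saddle connections.
Applying Lemma \ref{lemSelf}(1) to a longest one, we get a simple cylinder in a direction with three cylinders.
In all cases there is thus a direction of type $A^+$ or $A^-$.
In type $A^+$, let $e$ be a longest of the two self-adjacent saddle connections.
By Lemma \ref{lemSelf}, the direction of $D(e)$ has three cylinders and does not have type $A^+$.
It contains a simple cylinder, so it has type $A^-$.
\end{proof}

\subsection{Changing direction}
\begin{proof}[Proof of Theorem \ref{thSplit}]
Make a direction of type $A^-$ horizontal. Shear so that $\eps_2>0$, and rescale so that $h_2=1$.
Three vertical saddle connections of length one then cut the central cylinder $C_2$ into three rectangles.

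The rectangle over $e_0$ closes up to a vertical simple cylinder $E_0$.
For $i=1,3$, the union of $C_i$ with the adjacent rectangle is a torus with a vertical slit.
Its lattice is generated by $(c_i,0)$ and $(\theta_ic_i,1+h_i)$, where $\theta_i=\pm\arg(\eps_i)/2\pi$, with the same sign for both values of $i$.
The vertical direction is periodic, so $\theta_i$ is rational. Let $n_i$ be its denominator.
The slit torus is then a single vertical cylinder $E_i$, with
\[\text{circumference } n_i(1+h_i)\qquad\text{and height } c_i/n_i.\]
The vertical direction has type $A^+$, with slits of length one.

We claim that one of the following holds:
\begin{enumerate}
\item[(a)] $n_1=n_3=1$ and $m_1=m_3$;
\item[(b)] $n_1\geqslant2$ and $n_1\geqslant n_3$.
\end{enumerate}
We use Proposition \ref{propOdd}, which first gives $1\in I$.
If $I=\{1,3\}$, then $\eps_3=\lambda_1\eps_1$, so $n_1=n_3$ and the claim holds.
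Otherwise $2\in I$. Since $m_2=1$ and $\eps_2$ is real, all the $\eps_i$ are real, and $n_1,n_3\in\{1,2\}$.
If $n_1=2$ we are in case (b).
If $n_1=1$, then $\lambda_1\eps_1+\lambda_2\eps_2>0$. So $3\in I$ and $\eps_3>0$, and we are in case (a).

In case (a) we have $h_i=\mu c_i$ for $i=1,3$.
The cylinder $E_i$ has circumference $1+\mu c_i$ and modulus $c_i/(1+\mu c_i)$, and both increase with $c_i$.
As $c_1<c_3$, the longest vertical cylinder is $E_3$, and its modulus is not minimal.
This contradicts Proposition \ref{propOdd}(1) and (4) for the vertical direction.

In case (b), the heights $k_i=c_i/n_i$ satisfy $k_1<k_3$.
The circumference of $E_1$ is larger than two, so its self-adjacent saddle connection $e$ has length $|e|>1$.
Apply a vertical shear that makes $D=D(e)$ horizontal. It has circumference $k_1$ and height $|e|$.
A closed horizontal trajectory outside $D$ either stays in $E_3$ or crosses a slit, and in the second case it passes through all three vertical cylinders.
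Every other horizontal cylinder therefore has circumference at least $k_3$, and $D$ is the shortest one.
A horizontal cylinder crossing a slit has height at most one, so its modulus is at most $1/k_3<|e|/k_1$.

Thus $D$ is a simple cylinder, is the shortest in its direction, and does not have minimal modulus.
By Lemma \ref{lemTwo}, its direction has three cylinders. It does not have type $B$, nor type $A^+$ by Lemma \ref{lemSelf}(2), nor type $A^-$ by Proposition \ref{propOdd}(1) and (4).
This contradiction proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thOdd} and \ref{thMono}]
By Theorem \ref{thSplit}, a Veech surface in $\Hodd$ outside the Prym locus is not split.
So it is not primitive, and its monodromy is Zariski dense by Lemma \ref{lemDense}. This is Theorem \ref{thMono}.

A primitive Veech surface in $\Hodd$ thus lies in the Prym locus.
The anti-invariant part of $H^1(X,\R)$ is a rational subspace of dimension four containing $V_1$, so the trace field is quadratic.
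This field acts on the Prym variety by real multiplication with $\omega$ as an eigenform \cite{M06,McM06}.
By definition, $(X,\omega)$ then generates a component of $W_D(4)$, with $D$ not a square.
\end{proof}

\section{The hyperelliptic component}\label{secHyp}

Let $(X,\omega)\in\Hhyp$ be split. By Lemma \ref{lemTwo}, some direction has three cylinders.

\subsection{The cusps}
Consider any such direction, and make it horizontal.
After affine changes, $x=z^2$ and the poles are $\pm z_i$.
Put $\xi_i=z_i^2$ and $Q(\xi)=\prod(\xi-\xi_i)$. The residues of $\omega$ at the $z_i$ are proportional to $1/(z_iQ'(\xi_i))$.
As before the $\xi_i$ are collinear, and after a rotation their differences are real.
The $c_i$ being real, the $\xi_i$ then have the same argument, and we may assume that $z_1>z_2>z_3>0$.

The cusp is thus real and the diagram is a staircase, with simple cylinder $C_1$ and \emph{middle} cylinder $C_2$. Writing $e_j$ also for lengths,
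\[c_1=e_1,\qquad c_2=e_1+e_2,\qquad c_3=e_2+e_3,\qquad e_4=e_2,\qquad e_5=e_1.\]
Say that $C_i$ is \emph{aligned} if its vertical segments join each $e_j$ on its boundary to $e_{6-j}$, midpoint to midpoint.
This happens when $\eps_i<0$. When $\eps_i>0$, the cylinder is \emph{half-twisted} from this position.

Put $w_i=\xi_i/m_i$. By \eqref{orth}, $y$ is a multiple of $\sum_j w_jQ(\xi)/(\xi-\xi_j)$, with $\xi=z^2$.
With $K_i=\eps_i/Q'(\xi_i)$, the linear part of $f$ is a non-zero multiple of $\sum_{i=1}^3K_i$, and Proposition \ref{propEq} gives
\[\sum_{i\in I}K_i=\sum_{i\in I}K_iJ_i=0,\qquad\text{where } J_i=\sum_{j\neq i}\frac{w_i+w_j}{\xi_i-\xi_j}.\]
As $J_1>0>J_3$, Lemma \ref{lemReal} applies.
Let $\Delta_1=J_2-J_3$ and $\Delta_3=J_1-J_2$, so that $\Delta_1+\Delta_3>0$.
The vector $(K_i)$, with the entries outside $I$ replaced by zero, is proportional to $(\Delta_1,-\Delta_1-\Delta_3,\Delta_3)$.
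The signs of the $Q'(\xi_i)$ are $+,-,+$, and we obtain the following.

\begin{lemma}\label{lemHypCusp}
We have $m_2=1$. Shear so that $C_2$ is aligned, and let $i\in\{1,3\}$. Then $C_i$ is aligned or half-twisted.
If $\Delta_i>0$, it is aligned and $m_i=1$. If $\Delta_i<0$, it is half-twisted and $m_i=1$. If $\Delta_i=0$, then $m_i\geqslant2$.
\end{lemma}

In particular, if $\Delta_i>0$ then $C_i$ is aligned exactly when $C_2$ is. This holds for at least one $i$.

When the three cylinders are aligned, the vertical direction is a staircase whose cylinders $E_1,E_2,E_3$ have heights $e_3,e_2,e_1$ and circumferences $h_3$, $h_2+h_3$, $h_1+h_2$.

\begin{lemma}\label{lemAligned}
We have $\Delta_3>0$. If $C_2$ is aligned, then so are $C_1$ and $C_3$.
\end{lemma}
\begin{proof}
Align $C_2$, and rescale so that $h_i=m_ic_i$.
Suppose that $\Delta_3\leqslant0$. Then $\Delta_1>0$, so $C_1$ is aligned and $m_1=1$. The inequality $J_1\leqslant J_2$ gives
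\[2\,\frac{\xi_1+\xi_2}{\xi_1-\xi_2}+1<\frac{\xi_2+\xi_3}{\xi_2-\xi_3}.\]
Hence $\xi_2<2\xi_3$ and $\delta:=(\xi_2-\xi_3)/(\xi_1-\xi_3)<\frac13$.
Now $c_1/c_2=\delta z_2/z_1<\delta$ and $c_3/c_2=(1-\delta)z_2/z_3<\sqrt2(1-\delta)$.
Since $e_2=c_2-c_1>(1-\delta)c_2$, we get $e_1<\frac12e_2$ and $e_3<\frac12e_2$.

If $C_3$ is aligned, then $m_3\geqslant2$.
The modulus of $E_2$ is at most that of $E_1$ by Lemma \ref{lemHypCusp}, that is $e_3h_2\geqslant(e_2-e_3)h_3$.
The left side is less than $\frac34e_2^2$, and the right side is at least $2(e_2^2-e_3^2)>\frac32e_2^2$. This is impossible.

If $C_3$ is half-twisted, the vertical direction is a staircase with a simple cylinder of height $e_3$, a middle cylinder of height $\frac12(e_2-e_3)$, and a third cylinder of height $e_1$.
The core of $C_2$ meets vertical saddle connections only at their midpoints. It crosses the middle cylinder twice and each of the others once.
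So the middle cylinder is half-twisted and the other two are aligned, which contradicts Lemma \ref{lemHypCusp}.

Thus $\Delta_3>0$ in every direction with three cylinders, and $C_3$ is aligned.
If $C_1$ were half-twisted, the vertical cylinders $E_1$ and $E_2$ would be as above, while $E_3$ would have height $\frac12e_1$.
The core of $C_2$ would cross $E_2$ once and $E_3$ twice, again through midpoints.
Then $E_2$ would be aligned and $E_3$ half-twisted, although $\Delta_3>0$ for the vertical direction.
\end{proof}

\subsection{The remaining surfaces}
\begin{proof}[Proof of Theorem \ref{thAll}]
Align the three horizontal cylinders.
By Lemmas \ref{lemHypCusp} and \ref{lemAligned}, the moduli of the $C_i$ and of the $E_i$ are proportional to $(M,1,1)$ and $(M',1,1)$, where $M$ and $M'$ are positive integers.
Exchanging the two directions if necessary, we assume that $M\geqslant M'$.

Let $T'$ be the vertical multitwist. On the span of the $\gamma_i$, the map $(T-1)(T'-1)$ is given up to sign by
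\[A=\begin{pmatrix}M&M&0\\1&2&1\\0&1&M'+1\end{pmatrix}.\]
The vector of heights $(h_i)$ is the positive eigenvector of $A$, so the pair $(M,M')$ determines the orbit of the surface.
The line $(T-1)V_3$ is also invariant. It is spanned by $(m_ic_iy(p_i))_i$, which is proportional to $(z_1,-z_2,z_3)$.
Put $b=z_2/z_1$ and $d=z_3/z_1$, so that $0<d<b<1$. As $(1,-b,d)$ is an eigenvector of $A$,
\begin{equation}\label{eigen}
d=2b-1-Mb(1-b),\qquad b=\bigl(M'+1-M(1-b)\bigr)d.
\end{equation}
The first equation and $d>0$ imply that $b>1-1/M$.

Suppose that $M\geqslant3$. Then $\Delta_1=0$, which reads
\[(1+\tfrac1M)(b^2-d^2)^2=2(1-b^2)(1-d^2)(b^2+d^2).\]
By \eqref{eigen}, $b-d=(1-b)(1+Mb)$ and $1-d=(1-b)(2+Mb)$. Setting $\eta=d/b$, we get
\begin{equation}\label{final}
\frac{(1+\frac1M)(1+Mb)^2}{2(2+Mb)(1+b)}=\frac{(1+d)(b^2+d^2)}{(b+d)^2}<\frac{1+\eta^2}{1+\eta}<1.
\end{equation}
The left side is larger than $(M+1)b/(2+2b)$, which exceeds one if $M\geqslant4$, since then $b>1-1/M>2/(M-1)$.

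If $M=3$, then $b>\frac23$ and $d=3b^2-b-1$.
The left side of \eqref{final} is now $(2+12b+18b^2)/(6+15b+9b^2)$, which is larger than $\frac9{10}$.
As it is less than one, we have $d<\frac13$, and so $\eta<\frac12$.
The second equation of \eqref{eigen} and $M'\leqslant3$ give $\eta>\frac14$.
But then $(1+\eta^2)/(1+\eta)\leqslant\frac{17}{20}$, a contradiction.

Therefore $(M,M')$ is $(1,1)$, $(2,1)$ or $(2,2)$.
In the last case the positive eigenvector is $(1,1,1)$, and the surface is square-tiled after rescaling.
So $\Hhyp$ contains at most two primitive Teichm\"uller curves.
The double regular heptagon and the regular dodecagon generate two such curves \cite{V89}, which are distinct since their trace fields are $\Q(\cos\frac\pi7)$ and $\Q(\sqrt3)$.
Together with Theorem \ref{thOdd}, this proves Theorem \ref{thAll}.
\end{proof}

\end{document}
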